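\documentclass{article}
\usepackage{amsthm,amsmath,amssymb,titlesec,hyperref}
\newtheorem{theorem}{\sc{Theorem:}}[section]
\newtheorem{definition}[theorem]{\sc{Definition:}}
\newtheorem{lemma}[theorem]{\sc{Lemma:}}
\newtheorem{proposition}[theorem]{\sc{Proposition:}}
\titleformat{\section}{\normalfont\large\sc\centering}{\thesection.}{0.5em}{}
\newcommand{\R}{\mathbb{R}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\Ham}{\operatorname{Ham}_c}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}
\title{\textbf{\large LENS RIGIDITY FAILS FOR NONTRAPPING MANIFOLDS WITH STRICTLY CONVEX BOUNDARY}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent\textbf{Abstract:} A compact nontrapping surface with strictly convex boundary is determined by its scattering relation \cite{surfaces}. We prove that this is false in every dimension $n\geq3$, even if the travel times and the conformal class are known. The examples are smooth metrics on a ball, Euclidean near the boundary, and arbitrarily many of them can share the same data.

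\section{Introduction}
\subsection{\normalsize Lens Data}
Let $(M,g)$ be a compact Riemannian manifold with strictly convex boundary. Write $\partial_+(SM)$ and $\partial_-(SM)$ for the inward and outward unit vectors over $\partial M$. The manifold is \textit{nontrapping} if every geodesic reaches the boundary in finite time. The geodesic issuing from $(x,v)\in\partial_+(SM)$ then has a length $\tau(x,v)$ and a final velocity $\mathcal S(x,v)\in\partial_-(SM)$.

\begin{definition}
The map $\mathcal S$ is the scattering relation, and $(\mathcal S,\tau)$ are the lens data. The metric is lens rigid if these data and the boundary metric determine it up to a diffeomorphism fixing $\partial M$.
\end{definition}

For simple manifolds lens rigidity is Michel's conjecture \cite{michel}. It was proved for simple surfaces in \cite{pu} and within a conformal class in \cite{mukhometov,croke}. Versions for magnetic fields, connections and Higgs fields appear in \cite{dpsu,ainsworth}. The counterexamples of \cite{ck} have trapped geodesics, and it has been a standing question whether the absence of trapping is enough; see \cite{su,suv16}.

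There has been considerable evidence that it is. The analytic case was treated, under an assumption on conjugate points, in \cite{vargo}. In dimensions $n\ge3$ a strictly convex foliation gives rigidity, first shown in a conformal class \cite{suv16} and then in general \cite{suv21}, although even simple manifolds need not have such a foliation \cite{amar,lam}. Most recently, every nontrapping surface with strictly convex boundary was shown to be lens rigid \cite{surfaces}.

\subsection{\normalsize Summary of the Results}
We answer the question negatively in all remaining dimensions.

\begin{theorem}\label{main}
Let $n\geq3$ and $N\geq1$. There are smooth, mutually conformal metrics $g^{(0)},\dots,g^{(N)}$ on a closed ball $M\subset\R^n$, Euclidean near $\partial M$, which are nontrapping and have the same lens data, and no two of which are related by a diffeomorphism fixing $\partial M$.
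\end{theorem}

Thus the foliation hypothesis in \cite{suv16,suv21} cannot be weakened to nontrapping. Our metrics have conjugate points, so the theorem does not bear on Michel's conjecture.

The metric $g^{(0)}$ contains two small hyperbolic regions, which we call \textit{rooms}, joined by a thin tube. Some geodesics bounce between the rooms many times, drifting sideways until they escape. The other metrics are obtained by inserting $2^n$ small radial lenses in the rooms. The tube is designed so that their effects cancel exactly along every geodesic.

There are two difficulties. First, a metric depends on $n$ variables and a map of geodesics on $2n-2$, so one cannot expect to prescribe the action of the tube freely. Sections 2 and 3 develop a class of symplectic maps which is large enough for the cancellation (Section 5) and which can be realized exactly (Section 6). Second, no geodesic may be trapped, including those which cross the edge of the tube. This is arranged in Sections 4 and 7.

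Several tools are borrowed. Designing radial and stratified media by Abel inversion goes back to Herglotz and Luneburg \cite{luneburg}. The commutator device (\ref{comm}) is standard for transformation groups \cite{epstein}, and reordering a product by conjugating its factors is the Hurwitz move. For approximation of symplectic maps by shears see \cite{turaev}, and for realization problems with mirrors see \cite{ptt}. Cancellation between conjugate points, at the level of singularities, was found in \cite{folds,msu}. Our arrangement of signs on a cube resembles the switching components of discrete tomography.

\section{Preliminaries}
Put $m=n-1\geq2$. On $\R^{2m}$ we use coordinates $(x,p)$, and $e^H$ is the time-one map of $\dot x=\partial_pH$, $\dot p=-\partial_xH$. We write
\[K_V(x,p)=(x+\nabla V(p),p),\qquad \iota(x,p)=(x,-p).\]
$\Ham(O)$ consists of the time-one maps of time-dependent Hamiltonians compactly supported in $O$. A map is \textit{small} if it is uniformly close to the identity. A \textit{ridge function} is a function of one linear form.

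Let $\Gamma$ be the group generated by the maps $e^{a(l)}$ and $e^{a(l)l'}$, where $a\in C^\infty(\R)$ and $l,l'$ are independent, Poisson commuting linear forms. Let $\Gamma_0$ be the subgroup generated by the flows of
\begin{equation}\label{gens}
a(x\cdot e),\qquad a(p\cdot e),\qquad a(x\cdot e)(x\cdot e'),\qquad a\in C_c^\infty(\R),\quad e\perp e'.
\end{equation}
Polynomials are sums of ridge functions. Hence $\Gamma$ contains the affine symplectic group, and each element of $\Gamma$ agrees on any given compact set with an element of $\Gamma_0$.

\begin{definition}
A symplectic map is tame on a compact set if it agrees near that set with an element of $\Gamma$. Its components are then called tame coordinates. A function $V$ of $x$, or of $p$, is tame if $e^V$ is. A change of variables in $\R^m$ is tame if its cotangent lift is.
\end{definition}

\begin{lemma}\label{supply}
Write $x=(x_1,x')$. The following are tame on compact subsets of their domains.

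(i) The functions $b(x_1)P(x)$ with $P$ a polynomial, and the substitutions $x_2\mapsto a(x_1)x_2+b(x_1)$ with $a$ nowhere zero.

(ii) On $\{x_1>0\}$, the substitution $x_1\mapsto x_1^s$ for $s\neq0$, the polar chart $(|x|,x'/x_1)$, and inversion. Thus a M\"obius map is tame on any closed ball avoiding its pole.

(iii) The function $G(x)=\log(1+|x|^2)$.

Moreover, let $U$ be a linear combination of $\log|x|$ and ridge functions, and let $0<c_1<c_2$. There is a tame function on $\{|x|\le2\}$ equal to $U$ for $x_1\ge c_2$ and to $0$ for $x_1\le c_1$.
\end{lemma}
\begin{proof}
Tame functions form a vector space invariant under tame substitutions. The flow of $b(x_1)p_2$ lifts $x_2\mapsto x_2+b(x_1)$. Extracting the coefficient of $t$ in $(l(x')+tb(x_1))^{k+1}$ gives the functions in (i). So $\Gamma$ contains the flows of $b(x_1)x_2^2$ and $b(x_1)p_2^2$. Factoring $\operatorname{diag}(a,1/a)$ into unipotent matrices gives the lift of $x_2\mapsto a(x_1)x_2$.

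Three substitutions from (i) give
\[(x_1,x_2)\mapsto(x_1,x_2+\log x_1)\mapsto(e^{-x_2},x_2+\log x_1)\mapsto(e^{-x_2},\log x_1),\]
which conjugates $x_1\mapsto x_1^s$ to a linear map. For $b(x_1)>0$ and $j\ge2$ put $\varphi_j=x_j(b^2+x_2^2+\dots+x_{j-1}^2)^{-1/2}$. By (i), $(x_1,\varphi_2,\dots,\varphi_m)$ is a global tame chart, and
\[b^2+|x'|^2=b^2\prod_j(1+\varphi_j^2).\]
Taking $b=x_1$ on a compact interval proves the rest of (ii), and $b=\sqrt{1+x_1^2}$ proves (iii).

Finally, on $\{x_1\ge c_2,\ |x|\le2\}$ the function $U$ is a sum of a function of $x_1$ and terms $S(\varphi)$, where $S\in C_c^\infty$ and $(x_1,\varphi)$ is part of a global tame chart. Cut off the first. Replace the others by $S(\varphi+\beta(x_1))$, with $\beta=0$ for $x_1\geq c_2$ and $\beta$ large for $x_1\le c_1$.
\end{proof}

Let $l_1,\dots,l_{2m}$ be the forms $x_1,p_1,x_1+x_j,p_1+p_j$ ($j\ge2$). For $a_i\in C_c^\infty(\R)$ let $c_t$ be the iterated group commutator of the maps $e^{ta_i(l_i)}$, in this order. Its support is compact and lies within $O(t)$ of the box $\{l_i\in\supp a_i\}$. Call the $\Gamma$-conjugates of the maps $c_t$ \textit{elementary}. Let $\G(O)$ be generated by the elementary maps supported in $O$, and put $\G=\G(\R^{2m})$.

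A conjugate of $c_t$ depends only on the conjugating map near $\supp c_t$. Therefore $\G\subset\Gamma_0$. The group $\G$ is normalized by $\Gamma$, by $\iota$, and by dilations of $p$. We shall often use the commutator
\begin{equation}\label{comm}
[\gamma,C]=\gamma C^{-1}\gamma^{-1}C.
\end{equation}
It equals $\gamma$ on any set which $C$ moves off $\supp\gamma$, and it is supported in $\supp C\cup\gamma(\supp C)$. It belongs to $\G$ if $C$ does and $\gamma$ is tame on the support of each elementary factor of $C$.

\begin{lemma}\label{dense}
If $O$ is open and connected, every element of $\Ham(O)$ is a uniform limit of elements of $\G(O)$. Their elementary factors may be taken to have arbitrarily small supports.
\end{lemma}
\begin{proof}
We have $c_t=\Id\pm t^{2m}X_H+O(t^{2m+1})$, where $H$ is the iterated Poisson bracket of the $a_i(l_i)$. Thus $H=P(\partial)\prod a_i(l_i)$ for a homogeneous polynomial $P$. It is nonzero because each $l_j$, $j>1$, has nonzero bracket with an earlier form. By Euler's approximation of flows, it suffices to approximate Hamiltonians in $C^2$ by linear combinations of functions $H\circ\gamma^{-1}$, $\gamma\in\Gamma$, with small supports in $O$.

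A distribution $\mu$ on $O$ annihilating these functions satisfies $P(\partial)(\mu\circ\gamma)=0$ for all $\gamma\in\Gamma$. The symplectic group acts irreducibly on homogeneous polynomials of a given degree, so every $\mu\circ\gamma$ is a polynomial of degree less than $\deg P$. Taking polynomial shears of high degree shows that $\mu$ is constant. By the Hahn--Banach theorem all Hamiltonians of mean zero can be approximated. A nonzero mean can be offset in a tiny ball disjoint from the support, which changes the map arbitrarily little.
\end{proof}

\begin{lemma}\label{cutoff}
Let $D=K_F(\{0\}\times\{|p|\le r\})$ with $F$ smooth, and let $O$ be a bounded connected neighbourhood of $D$. Suppose $\Phi\in\Ham(O)$ is tame on $D$. Then $\Phi$ is a uniform limit of elements of $\G(O)$ which equal $\Phi$ near $D$.
\end{lemma}
\begin{proof}
Let $\gamma\in\Gamma$ equal $\Phi$ near $D$. A word for $\gamma$ gives a path $\gamma_t$ from $\Id$ to $\gamma$. If $\Phi_t$ is an isotopy defining $\Phi$, then $\Xi_t=\gamma_t^{-1}\Phi_t$ is a loop of embeddings near $D$. After inserting a loop of linear maps in the word, we may assume that its derivative at the centre of $D$ is a contractible loop.

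In symplectic coordinates in which $D$ is convex and centred at $0$, the homotopy $\Xi_t(0)+s^{-1}(\Xi_t(s\,\cdot)-\Xi_t(0))$ then shows that the loop of embeddings is contractible. Cutting off the Hamiltonians of a contraction gives a compactly supported Hamiltonian loop $\Lambda_t$, based at $\Id$, equal to $\Xi_t$ near $D$.

Cut off the functions $a$ in the word far away. Nothing above changes, and each generator is now supported in a slab. Choose a distant closed ball $B$ missing these slabs, $\overline O$ and the supports of the $\Lambda_t$. The isotopy $\Lambda_t^{-1}\Xi_t$ joins $\Id$ to $\gamma^{-1}\Phi$ and is the identity near $D\cup B$. Its Hamiltonian is the sum of a ridge function locally constant near $D\cup B$ and a function vanishing there. Splitting the flow, and applying Lemma~\ref{dense} to the second part on larger and larger balls, we find $\gamma_\nu\in\Gamma$ tending locally uniformly to $\Phi$, equal to $\Phi$ near $D$ and to $\Id$ on $B$.

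Lemma~\ref{dense} also provides $\Phi_\nu\in\G(O)$ tending to $\Phi$, and $C_0\in\G$ which is the identity near $D$ and maps a small open ball $B'\subset O$ into $B$. The disc $D$ can be shrunk within itself by a Hamiltonian isotopy, so there is $C_1\in\G(O)$ with $C_1(D)\subset B'$. The maps $k_\nu=C_0^{-1}\Phi_\nu^{-1}\gamma_\nu C_0$ fix $B'$ pointwise and tend locally uniformly to $\Id$. For large $\nu$, the maps $\Phi_\nu[k_\nu,C_1]$ have the required properties.
\end{proof}

\section{Radial Lenses}
In a metric $w(\rho)^2d\rho^2+\rho^2d\omega^2$, a geodesic with angular momentum $\ell$ lies in a plane through the centre and sweeps out the angle
\begin{equation}\label{sweep}
\Theta(\ell)=2\int_\ell^\infty\frac{\ell\,w(\rho)\,d\rho}{\rho\sqrt{\rho^2-\ell^2}}.
\end{equation}
For a smooth odd function $\theta$, the \textit{twist} by $\theta$ rotates each oriented geodesic in its plane through the angle $\theta(\ell)$, in the sense of its motion. It is the map $e^{S(\ell)}$ with $S'=\theta$. A \textit{lens} is a compactly supported radial change of a Euclidean or hyperbolic metric. It acts on geodesics by a twist.

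\begin{lemma}\label{lens}
If $\theta\in C_c^\infty(-\varepsilon,\varepsilon)$ is odd and $|s|$ is small, the twist by $s\theta$ is produced by a lens in $\{\rho<\varepsilon\}$. Every germ of a twist at $\ell=0$ is produced by a lens.
\end{lemma}
\begin{proof}
Adding $\rho^2b(\rho^2)$ to $w$ adds $\ell\int_{\ell^2}^\infty b(u)(u-\ell^2)^{-1/2}du$ to $\Theta$. Abel inversion gives a smooth $b$ with the required support, and $w$ stays positive for small $s$. If a germ is cut off at $\ell\sim\varepsilon$, the change in $w$ is $O(\varepsilon)$.
\end{proof}

We shall need to cut off a twist without leaving $\G$. The next lemma replaces a partition of unity. Write $\Delta_bF(\rho)=F(\rho)-F(\rho-b)$.

\begin{lemma}\label{partition}
Given $\varepsilon>0$ there is an integer $k$ with the following property. If $F\in C^\infty(\R)$ vanishes near $(-\infty,0]$, then $\Delta_1^kF(\rho)$ is a finite sum of functions $V_i(\rho,\omega)$, $\omega\in S^{m-1}$, each supported over a cap of diameter less than $\varepsilon$. Near its cap, $V_i$ is a linear combination of functions $F(\rho-b(\omega))$, where $b\ge0$ is a sum of functions of single tame coordinates of the gnomonic chart.

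Consequently every smooth radial function on $\R^m$ vanishing near $0$ is tame.
\end{lemma}
\begin{proof}
Take gnomonic coordinates $t_{j1},\dots,t_{j,m-1}$ about finitely many points of the sphere, and a narrow bump function $\beta$, so that the sets $\{\beta(t_{ji})=1\text{ for all }i\}$ cover. Let $D_j=\prod_i\Delta_{\beta(t_{ji})}$, extended by zero outside the $j$-th chart. At every point some $D_j$ equals $\Delta_1^{m-1}$, so
\[\prod_j(\Delta_1^{m-1}-D_j)=0.\]
Expanding gives the decomposition. Only neighbouring charts occur together in a nonzero term. In one of them, each coordinate of another is a quotient of affine functions. It is therefore a ridge function or, by Lemma~\ref{supply}(i), a tame coordinate.

Any radial function vanishing near $0$ has the form $\Delta_1^kF(|x|)$. Extend the polar chart over the $j$-th cap to a global tame chart by taking $t=x'/b(x_1)$ and $\rho=x_1\sqrt{1+|t|^2}$, where $b>0$ and $b=x_1$ for $x_1$ above a small threshold. A term containing $D_j$ is tame in this chart, and it vanishes wherever the chart differs from the polar one.
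\end{proof}

\begin{lemma}\label{twist}
Let $\ell(x,\xi)=\frac12(1+|x|^2)|\xi|$, the round norm in stereographic coordinates.

(i) For $S\in C_c^\infty(0,\infty)$, the map $e^{S(\ell)}$ is tame near each point whose orbit stays in the chart.

(ii) There is $r_1>0$ such that for every $\varepsilon>0$ there are a nonzero $S\in C_c^\infty(0,\varepsilon)$ and, for small $s$, elements of $\G(\{|x|<\frac14,\ |\xi|<\varepsilon\})$ which equal $e^{sS(\ell)}$ over $|x|\le r_1$ and tend uniformly to $\Id$ as $s\to0$.
\end{lemma}
\begin{proof}
Rotations of the sphere are locally tame, so we may move a given base point to $|x|=\frac12$. There the substitution $y=2x/(1+|x|^2)$ is tame, by Lemma~\ref{supply} and the identity
\[\frac{1-|y|}{1+|y|}=\Big(\frac{1-|x|}{1+|x|}\Big)^2.\]
If $\zeta$ is dual to $y$ and $\omega=\zeta/|\zeta|$, then $\ell=|\zeta|\cos\vartheta$, where $\sin\vartheta=y\cdot\omega$.

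Restrict $\omega$ to a small cap and use the polar chart in $\zeta$. Then $|\zeta|$ and $\sin\vartheta$ are conjugate tame coordinates. Regard $\sin\vartheta$ and the gnomonic coordinates of $\omega$ as base variables. Up to sign, $\ell$ generates the lift of $\partial_\vartheta$. By the identity above we may replace $\sin\vartheta$ by $q=\tan(\vartheta/2)$. Let $u$ be any tame coordinate of the gnomonic chart, rescaled to be small, and put
\[u'=u+\arctan q,\qquad q'=\frac{q-\tan u'}{1+q\tan u'}=-\tan u.\]
This change is tame: its second step is a product of affine maps in $q$ and in $1/(q+2)$, with coefficients depending on $u'$. Now $\partial_\vartheta=\frac12\partial_{u'}$, so $\ell$ is a tame coordinate. Subdividing an orbit proves (i).

The flow of $a(q')u'$ fixes $\vartheta$ and $\omega$, and adds to $\ell$ any prescribed positive function of $u$. Hence the functions $\ell-b(\omega)$, with $b$ as in Lemma~\ref{partition}, are tame coordinates too. Take $0\neq F\in C_c^\infty(0,\infty)$ in that lemma. The flows of the functions $V_i(\ell,\omega)$ commute, and for small times they are tame on compact sets over the corresponding caps.

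Let $y_0$ correspond to $x=0$. Choose $d$ so that $|y-y_0|<d$ lies in the chart and in $\{|x|<\frac14\}$, and take the caps much smaller than $d$. Let $O_i$ be the set where $|y-y_0|<d$, $\zeta\ne0$, and $\omega$ lies near the $i$-th cap. Let $E_i\subset O_i$ be the compact set where $|y-y_0|\le d/20$ and $(\ell,\omega)$ lies in a small closed neighbourhood of $\supp V_i$. Choose $a=\pm\arcsin$ near the values of $y\cdot\omega$ on $E_i$, supported close to those values, with the sign such that $Y=e^{ta(y\cdot\omega)}$ replaces $(\ell,\omega)$ by $(\ell-t,\omega)$ on $E_i$. The flow of $|\zeta|$ for time $d/2$ moves $E_i$ off $\supp Y$ within $O_i$. By Lemma~\ref{dense}, some $C\in\G(O_i)$ does so too. For small $t$, the map $Y_i=[Y,C]\in\G(O_i)$ is small and equals $Y$ on $E_i$. Fix such a $t$. For small $s$,
\[\prod_i Y_i^{-1}e^{sV_i}Y_ie^{-sV_i}\]
belongs to $\G(\bigcup O_i)$ and tends to $\Id$ with $s$. Over $|y-y_0|\le d/40$ it is the flow of $-s\Delta_t\Delta_1^kF(\ell)$. Dilating the fibres proves (ii).
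\end{proof}

\section{A Nontrapping Model}
Each room is modelled on the hyperbolic upper half-space over $\R^m$. An oriented geodesic has coordinates $(x,p)$, where $p$ is its horizontal momentum, and $x$ is its forward endpoint in room 1 and its backward endpoint in room 2. Below, upper signs refer to room 1. Reversal of orientation is
\[\iota_{1,2}(x,p)=(x\mp2p/|p|^2,-p).\]
In the \textit{centred coordinates} $(z,p)$, where $z=x\mp p/|p|^2$, both reversals become $\iota$. By Lemma~\ref{partition} these coordinates are tame away from $p=0$.

Angular momentum about the point $(0,1)$ is the function $\ell$ of Lemma~\ref{twist}, with $\xi=p\mp\nabla G(x)$. The geodesics through this point with $p\neq0$ form the set
\[\Sigma=\{z=\epsilon\sqrt{1-|p|^2}\,p/|p|^2:\ \epsilon=\pm1,\ 0<|p|\le1\}.\]
Those descending through it in room 1, or ascending in room 2, form the \textit{direct branch} $x=\pm A(p)$, where $A(p)=p/(1+\sqrt{1-|p|^2})$.

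We now construct a smooth map $\psi_0$ from room 1 to room 2. It will be perturbed in the next section. All constants are fixed here.

\medskip\noindent\textit{The drift.} Fix $r<\min(r_1/10,1/100)$, and put $c=r/\sqrt m$ and $c_0=c/20$. Let
\[D=\{x=A(p),\ |p|\le5r\},\qquad \N=\{|x-A(p)|<1,\ |p|<3/5\}.\]
Then $\N\cap\iota_1\N=\emptyset$. Shrinking the direct branch within itself, and using Lemma~\ref{dense}, we find a thin connected neighbourhood $\N_0\subset\N$ of its part over $|p|\le\frac12$, and a map
\begin{equation}\label{shrink}
C_*\in\G(\N\cap\{|p|>c_0/2\})\quad\text{with}\quad C_*^{-1}(\N_0)\subset\{|p|<c_0\}.
\end{equation}
Choose a radial $V_0\in C_c^\infty(\{|p|<1\})$ with $\nabla V_0=2\varsigma(|p|)A(p)$. Here $\varsigma=1$ on $[0,7r]$ and $0\le\varsigma<1$ beyond. We take $\varsigma$ so close to $1$ on $[0,\frac12]$ that $K_{V_0}$ carries the direct branch of room 2 over $|p|\le\frac12$ into $\N_0$. As a map from room 1 to room 2, $K_{-V_0}$ reads $K_{U_0}$ in centred coordinates, where $U_0=2\log|p|-V_0$. The radial derivative $U_0'$ is positive, and
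\begin{equation}\label{drift}
U_0'\geq2\sqrt{1-|p|^2}/|p|\quad\text{on }0<|p|\le1,\quad\text{with equality only for }|p|\le7r.
\end{equation}

\noindent\textit{The sheets.} For $1\le j\le m$ choose an odd function $h_j$ on $\{|p|\le2\}$ with $\partial_jh_j>0$, equal to $p_j$ for $|p_j|\le c/4$ and to $2U_0+\text{const}$ for $p_j\ge c/2$. Interpolation in $p_j$ achieves this if the constant is large. Write $h_j(p)=p_j+\beta_j(p)-\beta_j(-p)$, with $\beta_j$ supported in $p_j\geq c/4$. There is $c'>0$ such that, on $c_0\le|p|\le2$, the vector $\nabla h_j$ is parallel to $p$ only where $|p_j|>c'|p|$. At such points $\nabla h_j\cdot p$ has the sign of $p_j$.

For each $j$ fix two compactly supported isotopies of $p$-space:
\begin{itemize}
\item[(A)] one in $\{p_j>c/8,\ |p|<2\}$, moving $\{|p|\le1\}$ into $\{p_j<c/6\}$;
\item[(B)] one in $\{p_j>0,\ 3r<|p|<2\}$, along rays towards $0$, moving $\{|p|\le1,\ p_j\ge c'|p|\}$ into $\{|p|<4r\}$.
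\end{itemize}
Choose $M_0>20/c_0$ so that their lifts keep $\Sigma\cap\{|p|\ge c_0\}$ inside $|z|<M_0$. For an odd function $H$, call $K_H(\Sigma\cap\{|p|\ge c_0\})$ its \textit{sheet}, and
\[\{|z-\nabla H(p)|<M_0,\ c_0\le|p|<2\}\]
its \textit{territory}. Both are $\iota$-invariant. After conjugation by $K_H$ and a cutoff, (A) and (B) give Hamiltonian motions of the sheet supported in its territory.

For $\sigma\in\{0,1\}^m$ put
\[a_\sigma=\sum\sigma_jk_je_j,\qquad H_\sigma=\sum\sigma_jk_jh_j,\]
with integers $1\ll k_1\ll\dots\ll k_m$. The lenses will be centred at $(a_\sigma,1)$ in both rooms. If the $k_j$ increase fast enough, the following hold, and persist under $C^1$-small changes of the $h_j$.
\begin{itemize}
\item[(P1)] The territories of the $H_\sigma$ are disjoint. This remains so if some of the $h_j$ are replaced by $p_j$.
\item[(P2)] Let $\mathcal A_j$ be the union of the territories with $\sigma_j=\dots=\sigma_m=0$. If a line $\{(z+tp,p):t\in\R\}$ comes within distance $1$ in $z$ of both $\mathcal A_j$ and $K_{k_jh_j}\mathcal A_j$, then $|p_j|>c'|p|$. If $p_j>0$, it passes all of the first set before reaching the second.
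\end{itemize}
For $j=1,\dots,m$ in turn, let $C_j$ apply (A) to the current sheets with $\sigma_j=1$, starting from the sheets of the functions $a_\sigma\cdot p$. Put $Z_j=[K_{k_j\beta_j},C_j]$. It is supported in $p_j>c/8$, so $Z_j\,\iota Z_j\iota$ commutes with $\iota$. This map equals $K_{k_j(h_j-p_j)}$ near the sheets with $\sigma_j=1$, and $\Id$ near the others. The composition $T$ of these $m$ maps commutes with $\iota$, is compactly supported in $2c_0<|p|<2$, and satisfies
\begin{equation}\label{T}
T=K_{H_\sigma-a_\sigma\cdot p}\quad\text{near the sheet of }a_\sigma\cdot p.
\end{equation}
Let $T_i$ be $T$ acting in the centred coordinates of room $i$, and set
\[\psi_0=T_2^{-1}K_{-V_0}T_1.\]

\noindent\textit{The aperture.} Let $O_\eta$ be a one-parameter group of rotations of the sphere which moves $x=0$. Let $H^{\rm loc}\in C_c^\infty(\N_0)$ agree near $D$ with the Hamiltonian, linear in $\xi$, of its cotangent lift. The function $H^{\rm loc}(x,0)$ vanishes at $0$ with nonzero differential. Since $m\geq2$, there is a function $u(x)$ without critical points, equal to $H^{\rm loc}(x-a_\sigma,0)$ near each $a_\sigma$ and to $-x_1$ outside a compact set. Indeed, compose $-x_1$ with a compactly supported diffeomorphism having suitable germs at the $a_\sigma$.

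Choose $L_0$ so that the territories of the $H_\sigma$ lie in $|z|<L_0-1$. Choose $Q$ so that $|x|<Q-10$ on $\supp T_1$, on $\supp(u+x_1)$, on the translates of $\N$ by the $a_\sigma$, and on $T_1^{-1}\{|z|\le L_0+1,\ r\le|p|\le2\}$.

There are $Q_1>Q+1$, a cone $\C=\{\nu:|\nu|\le C\nu_1\}$ and a smooth function $\mathsf v$ with
\begin{equation}\label{v}
\mathsf v=0\ \text{ for }|x|\le Q+1,\qquad \mathsf v=x_1\ \text{ for }|x|\ge Q_1,\qquad\nabla\mathsf v\in\C.
\end{equation}
To see this, write $x_1$ as a sum of $m$ independent forms $l_i$ with $\partial_1l_i>0$. Let $\mu$ be nondecreasing, zero on a large interval about $0$, and the identity far out. Then $\sum\mu(l_i)-x_1$ is bounded, and $\partial_1\sum\mu(l_i)$ has a positive lower bound near infinity. Interpolate slowly from $\sum\mu(l_i)$ to $x_1$.

The next definition describes the limiting motion of a geodesic between the rooms. Fix an even cutoff $0\le\chi_1\le1$ equal to $1$ on $[0,4]$, and put
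\[J(x,p)=(x-\chi_1(|p|)p,\,p),\qquad\hat\iota_{1,2}(x,p)=\big(x\mp(2p/|p|^2+2p),\,-p\big).\]

\begin{definition}
A link for a map $\psi$ is a pair of points $(x,p)$ and $J\psi J(x,p+\nu)$, its first and second sides, where $|x|\le Q_1$, $\nu\in\C$, and $\nu=0$ if $|x|<Q$. Two links are joined on side $i$ if $\hat\iota_i$ exchanges their $i$-th sides. A complete chain is a nonempty sequence of links, finite or infinite in either direction, joined alternately on sides 1 and 2, in which every unjoined side has momentum zero.
\end{definition}

\begin{lemma}\label{chains}
Fix a bound for $\sup|\psi-\Id|$. If $\psi$ is close enough to $\psi_0$ on a large enough ball, it has no complete chain with more than one link.
\end{lemma}
\begin{proof}
The positions of all sides are bounded, so the momenta at joins are bounded above and away from zero. By a diagonal argument it suffices to treat $\psi_0$.

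The maps $J^{-1}T_1J$ and $JT_2J^{-1}$ commute with $\hat\iota_1$ and $\hat\iota_2$ respectively. Both are the identity near $p=0$, and the first is the identity for $|x|\ge Q$. Using them as changes of coordinates, we may assume that $T=\Id$.

Follow the chain, counting the momentum as $\pi=p$ on links traversed from side 1 to side 2, and as $\pi=-p$ on the others. Joins preserve $\pi$, and each link adds $\nu\in\C$ to it. A finite chain starts and ends with $\pi=0$. Hence $\pi=0$ throughout, and there is no join. Along an infinite end, $\pi$ is bounded and monotone with respect to $\C$, so it has a limit $\pi_\infty\neq0$. The displacement over one link and one join tends to
\[\nabla U_0(\pi_\infty)+2(1-\chi_1(|\pi_\infty|))\pi_\infty\neq0.\]
This contradicts the boundedness of the positions.
\end{proof}

\section{Cancellation of the Lenses}
\begin{proposition}\label{cancel}
There are a map $\psi\in\Gamma_0$, with $\psi-\Id$ bounded and with no complete chain, and nontrivial lenses in small balls about the points $(a_\sigma,1)$ of both rooms, with the following property. Suppose the rooms lie in a manifold so that a geodesic leaving room 1 with coordinates $(x,p)$, where $|x|\le Q-5$ and $|p|\le3$, next enters room 2 with coordinates $\psi(x,p)$. Consider a geodesic which visits the rooms finitely often. Inserting the lenses, while keeping its initial part fixed, does not change its final part.
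\end{proposition}
\begin{proof}
We choose in turn a small $\eta>0$, approximations with errors much less than $\eta$, a lens radius $\varepsilon$, a lens strength $s$, and the approximations in Step 5.

\medskip\noindent\textit{Step 1: tame versions of the data.} Approximate the Fourier integral of $V_0$ by Riemann sums, and cut off each cosine far away. This gives an even function $V$, a finite sum of functions $a(p\cdot e)$ with $a\in C_c^\infty$, which is $C^2$-close to $V_0$ on a large ball and has a fixed bound on $|\nabla V|$. Put $B=K_{-V}\in\Gamma_0$ and $U=2\log|p|-V$.

By Lemma~\ref{supply}, we can cut off $2U+\text{const}-p_j$ tamely between $p_j=c/2$ and $p_j=3c/4$. Correct it by $b(p_j)P(p)$, with $b$ supported in $(c/5,c)$ and $P$ a polynomial. In this way we replace $\beta_j$ by a $C^2$-close tame function supported in $p_j>c/5$, for which
\begin{equation}\label{match}
\nabla h_j=\pm2\nabla U\quad\text{on }\{\pm p_j\ge c,\ |p|\le2\}.
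\end{equation}
Approximate the maps $C_j$ by Lemma~\ref{dense}. We obtain new maps $T_i\in\G$, close to the old ones, which commute with $\iota_i$ and satisfy (\ref{T}) on fixed neighbourhoods of the sheets.

\medskip\noindent\textit{Step 2: matching the direct branches.} Let $\gamma_\eta$ be the cotangent lift of $x\mapsto-O_\eta x$, from the coordinates $(x,\xi)$ of room 1 to those of room 2. It is tame on $D$ and preserves $\ell$. Near $D$,
\[B^{-1}\gamma_\eta=K_{V-V_0}\circ(K_{V_0}\gamma_0)\circ e^{\eta H^{\rm loc}}.\]
The middle factor fixes the Lagrangian $\tilde x:=x-A(p)=0$ pointwise. Conjugating it by dilations of $\tilde x$ joins it to $\Id$, with a Hamiltonian which is $O(|\tilde x|^2)$. Cutting this off close to $\tilde x=0$ gives an arbitrarily small element of $\Ham(\N_0)$. The first factor can be cut off directly. By Lemma~\ref{cutoff} there is $W_+\in\G(\N_0)$ with
\[W_+=B^{-1}\gamma_\eta\ \text{ near }D,\qquad W_+=e^{\eta H^{\rm loc}}+o(\eta).\]

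Choose $H^{\rm far}$, compactly supported in $\{|p|<c_0\}$ away from the translates $D+a_\sigma$, such that
\[H^{\rm far}(x,0)+\sum_\sigma H^{\rm loc}(x-a_\sigma,0)=u(x)\quad\text{for }|x|\le Q_1+1.\]
By Lemma~\ref{dense} there is $Z\in\G$, supported in the same open set, with $Z=e^{\eta H^{\rm far}}+o(\eta)$.

Take $\varepsilon$ so small that the relations stated near $D$ hold on a $C\varepsilon$-neighbourhood of it, with $C$ large, and that $Z=\Id$ on the translates of this neighbourhood. Let $\tau_i=e^{sS(\ell)}$ in room $i$, with $S$ from Lemma~\ref{twist}(ii). Let $\tilde\tau_2$ be the cutoff of $\tau_2$ given there, and set
\[W_-=B^{-1}\tilde\tau_2^{-1}B\,W_+\in\G(\N_0).\]
A pair of lenses of \textit{type} $+$ has twists $(\tau_1,\tau_2^{-1})$, and a pair of type $-$ has twists $(\tau_1^{-1},\tau_2)$. They exist by Lemma~\ref{lens}. Near $D$, both $BW_+$ and $BW_-$ conjugate $\tau_1$ to $\tau_2$. At $a_\sigma$ we place a pair of type $(-1)^{|\sigma|}$.

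\medskip\noindent\textit{Step 3: the map $\psi$.} Put $\tilde W_\pm=[W_\pm,C_*]$. These maps are small and supported in $\N\cap\{|p|>c_0/4\}$. By (\ref{shrink}) they equal $W_\pm$ on $|p|\ge c_0$. Define
\[\hat W_\pm=(\iota_1\tilde W_\pm\iota_1)W_\pm,\qquad W^\sharp_\pm=(\iota_1\tilde W_\pm\iota_1)\tilde W_\pm.\]
They lie in $\G$ and agree on $|p|\ge c_0$, and $W_\pm^\sharp$ commutes with $\iota_1$. Let $\hat W$ and $W^\sharp$ be the products of their translates by the $a_\sigma$, of the appropriate types. The translates have disjoint supports. We shall take
\begin{equation}\label{psi}
\psi=(E_2T_2)^{-1}B\,E_1T_1\hat WZ\in\Gamma_0.
\end{equation}
The maps $E_i\in\G$ are constructed in Step 5. They are small, commute with $\iota_i$, are supported in $2r<|p|<2$, and equal $\Id$ near the sheets over $|p|<4r$.

Such a map $\psi$ has no complete chain. By Lemma~\ref{chains} we need only exclude a single link with both momenta zero. Over $|x|\le Q_1+\frac12$, points of $\psi^{-1}\{p=0\}$ satisfy $p=\eta\nabla u(x)+o(\eta)$. This is never zero. For $|x|\geq Q-1$ it equals $-\eta e_1+o(\eta)$, which is not in $\C$. So there is no such link.

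\medskip\noindent\textit{Step 4: transit maps.} Describe a visit to room 1 by the centred coordinates of its image under $E_1T_1W^\sharp$, and a visit to room 2 likewise using $E_2T_2$. Call these the \textit{adapted coordinates}. They respect reversal, and $U$ is even. Hence, for $r<|p|<2$, passage between the rooms in either direction is $K_U$. The lenses act at each visit by maps $G_1,G_2$ supported near the sheets of the $H_\sigma$.

Call any such pair of small maps, supported near some of the sheets and satisfying $\iota G_i\iota=G_i^{-1}$, a \textit{configuration}. Its \textit{transit map} on $2r<|p|<2$ is
\[\Omega=\lim_{k\to\infty}K_{2U}^{-k}\,(K_UG_2K_UG_1)^{2k}\,K_{2U}^{-k}.\]
Orbits cross the territories in a bounded number of steps. So the limit is locally attained, and $\Omega$ is small. It commutes with $K_{2U}$ and satisfies $\iota\Omega\iota=\Omega^{-1}$. For the configurations below it is locally tame, by Lemma~\ref{twist}(i).

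Let $\mathcal B_0^\pm$ be the configuration of a single pair of type $\pm$ at the origin, with its twist in room 1 conjugated by $W_\pm^\sharp$. We claim that the transit maps satisfy
\begin{equation}\label{base}
\Omega_0^-=(\Omega_0^+)^{-1},\qquad\Omega_0^\pm=\Id\ \text{ on }|p|<4r.
\end{equation}
Put $a=W_+\tau_1W_+^{-1}$ and $b=B^{-1}\tau_2B$, near the direct branch. By (\ref{drift}), an orbit meets the lenses at most twice. If it does so twice, then $|p|<8r$, and the orbit or its reverse passes from the direct branch of room 1 straight to that of room 2. In that region $\tilde\tau_2=\tau_2$, so
\[\Omega_0^+=b^{-1}a,\qquad\Omega_0^-=b\,(b^{-1}a^{-1}b)=a^{-1}b.\]
Also $a=b$ for $|p|<4.5r$. For $|p|\geq8r$, (\ref{drift}) shows that $B^{-1}\tilde\tau_2B$ and $a$ have disjoint supports. There an orbit meets at most one lens, once, and the two types act by inverse maps. Together with reversibility, this proves (\ref{base}).

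\medskip\noindent\textit{Step 5: induction.} We construct configurations $\mathcal B_j^\pm$, on the sheets with $\sigma_{j+1}=\dots=\sigma_m=0$, whose transit maps are mutually inverse and equal $\Id$ on
\[\{|p|<4r\}\cup\bigcup_{i\le j}\{|p_i|\geq2c\}.\]
Write $K=K_{k_jh_j}$, $\Omega=\Omega_{j-1}^+$ and $\Omega'=K\Omega^{-1}K^{-1}$. Let $\mathcal B_j^+$ consist of $\mathcal B_{j-1}^+$ and the $K$-conjugate of $\mathcal B_{j-1}^-$. By (P2), its transit map is $\Omega'\Omega$ on a neighbourhood of $\{p_j\ge0\}$. On $p_j\ge c$ we have $K=K_{2U}^{k_j}$ by (\ref{match}), so $\Omega'\Omega=\Id$ on $p_j\ge2c$. Reversibility gives the same on $p_j\le-2c$. The earlier identities persist because $K$ preserves $p$.

For $\mathcal B_j^-$, begin with $\mathcal B_{j-1}^-$ and the $K$-conjugate of $\mathcal B_{j-1}^+$. Near $\{p_j\ge0\}$ this has transit map $\Omega'^{-1}\Omega^{-1}$, whose factors are in the wrong order. We correct the order by conjugating the second block.

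Consider a sheet of that block in room 1. Let $C\in\G$ approximate the motion (B) in its territory, with elementary factors so fine that $\Omega^{-1}$ is tame on their supports. By (P2), $\Omega=\Id$ on the part of this territory where $|p_j|<c'|p|$, and also where $|p|<4r$. So $C$ moves the half $p_j\ge0$ of the sheet off $\supp\Omega$. Therefore $Y=[\Omega^{-1},C]\in\G$ is small, is supported in the half $p_j>0$ of the territory, and equals $\Omega^{-1}$ near that half of the sheet. Conjugate the lens map on this sheet by $Y\,\iota Y\iota$. In room 2 do the same with $K_U\Omega K_U^{-1}$ in place of $\Omega$. This defines $\mathcal B_j^-$. Near $\{p_j\ge0\}$ its transit map is
\[(\Omega^{-1}\Omega'^{-1}\Omega)\,\Omega^{-1}=(\Omega'\Omega)^{-1}.\]
Reversibility gives $\Omega_j^-=(\Omega_j^+)^{-1}$ on the other half, which completes the induction.

Since $2c\sqrt m=2r$, the transit map of $\mathcal B_m^+$ is the identity. Let $E_i$ be the product of the conjugations accumulated on its sheets in room $i$. By (P1), different sheets do not interfere. These maps have the properties required in Step 3, and our lenses have configuration $\mathcal B_m^+$ in adapted coordinates.

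\medskip\noindent\textit{Step 6: conclusion.} Follow a geodesic without lenses. Call a maximal string of consecutive visits with adapted coordinates in $\{|z|\le L_0,\ 3r<|p|<3/2\}$ a \textit{run}. By the choice of $Q$, the model of Step 4 describes a run exactly, with or without lenses. The run contains all encounters of the model orbit with the lenses. Since the transit map is trivial, the perturbed and unperturbed geodesics agree after a run if they agree before it.

Every other encounter with a lens has $|p|<3.5r$. Up to reversal, it is part of a passage which descends through $(a_\sigma,1)$ in room 1 and next ascends through $(a_\sigma,1)$ in room 2, meeting no lens in between. There (\ref{T}) and (\ref{psi}) show that $\psi$ is the translate of $BW_\pm$, so the two twists cancel. Induction along the geodesic finishes the proof.
\end{proof}

\section{Realizing Symplectic Maps by Metrics}
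Let $\Phi$ be a germ, at a line $\lambda$, of a map of the space of oriented lines in $\R^n$. Call $\Phi$ \textit{realizable} if, for any points of $\lambda$ and $\Phi(\lambda)$, there is a germ of a Riemannian metric along a geodesic segment whose ends are identified with Euclidean neighbourhoods of these points, and whose geodesics induce $\Phi$. Realizable germs can be composed. We denote the direction of a line by $v$.

\begin{lemma}\label{elements}
The following germs are realizable:

(i) isometries and twists;

(ii) flows of functions of $v\cdot e$, where $0<|v\cdot e|<1$;

(iii) flows of functions of $(v\cdot e,v\cdot e')$ homogeneous of degree one, where $e\perp e'$ and both variables are nonzero.

Moreover, let $S=\mathsf A\,a((\,\cdot-u_0)/\lambda)$ with $a\in C_c^\infty$ fixed, $\lambda\to0$ and $\mathsf A\lambda^{-3/2}\to0$. Then the flows of $S(v\cdot e)$ and $(v\cdot e')S(v\cdot e/v\cdot e')$ are realized on a fixed neighbourhood by metrics converging in $C^1$. The same holds if $S\to0$ in $C^\infty$.
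\end{lemma}
\begin{proof}
Consider $dt^2+\rho(t)^2d\omega^2$ near a radial geodesic, with $\rho=t$ near the centre, $\rho>0$ afterwards, and $\rho=t_1-t$ near the exit. Both ends are flat. By conservation of angular momentum, the induced map is a twist followed by an isometry taking the centre $t=0$ to the centre $t=t_1$. A lens at the first centre cancels the twist, by Lemma~\ref{lens}. The exit can lie at any distance \textit{before} the second centre. Thus we can move the point of exit backwards along a line, and hence realize all isometries. In particular, it suffices to realize a germ for one choice of entry and exit points. Every twist is a product of weak ones, so (i) follows.

Next consider, in coordinates $(t,X)$, the dual metric
\[w(t)^{-2}\xi_t^2+|\xi|^2+f(t)\,q(\xi),\qquad q(\xi)=|\xi|^2\ \text{ or }\ \xi_1^2.\]
Here $f=0$ and $w=1$ for $t\le0$, and $f'>0$ for $t>0$. A geodesic entering with normal component $v_t>0$ turns back where $f=u:=v_t^2/q$. We take $f(t)=t$ near the turning point. Up to a reflection and a sign, the induced map is the flow of
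\[2\sqrt q\int_{t>0}w(t)\,(u-f(t))_+^{1/2}\,dt.\]
This has the form (ii) or (iii), according to the choice of $q$. To add $\sqrt q\,S(u)$, Abel inversion tells us to add to $w$ a constant multiple of $\int_{u<t}S''(u)(t-u)^{-1/2}du$. For $S$ of amplitude $\mathsf A$ and width $\lambda$ this is $O(\mathsf A\lambda^{-3/2})$. In the coordinate $\int w\,dt$, a uniformly small change of $w$ is a $C^1$-small change of the metric, and it occurs only near the turning point. This proves the last assertions, once the unperturbed map has been cancelled.

A germ vanishing to second order can be cut off with $\mathsf A=O(\lambda^2)$, so it can be added. The remaining $1$-jet can be adjusted by a linear function of $v$, which generates a translation. This proves (ii) and (iii), and supplies that cancellation.
\end{proof}

We use three charts on the space of lines. Let $\mathsf s:\R^m\to S^m$ be a stereographic parametrization, and fix $|X_0|=1$, so that $d\mathsf s$ is isometric at $X_0$. If $y$ is the point of a line nearest a chosen origin, \textit{chart I} is given by $v=\mathsf s(X)$ and $P=-\mathsf s^*y$. A line has coordinates $(X,P)$ in \textit{chart II} if its reverse has coordinates $(X,-P)$ in a chart of type I. The identity map from chart I to chart II is induced by an isometry matching the origins. In \textit{chart III}, used for $0<v_n<1$, the line passes through $(2X,0)$ and $P=2(v_1,\dots,v_m)$.

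\begin{lemma}\label{charts}
In chart III all affine symplectic germs are realizable. So are the translations from chart III to chart I near $(X_0,0)$, and their inverses. The last assertions of Lemma~\ref{elements} hold for the flows of $S(P_1)$ and $P_2S(P_1)$ near any point.
\end{lemma}
\begin{proof}
In $dt^2+\rho(t)^2dX^2$, let $\rho$ increase from the constant $2$ to $e^t$. A line $(X,P)$ of chart III becomes the hyperbolic geodesic with momentum $P$ and forward endpoint $X+\nabla F(P)$, with $F$ radial. Lemma~\ref{elements}(ii) removes $F$. Further along this geodesic, change to a flat metric radially about $(0,1)$. After removing a twist, we obtain the line $(X,P-\nabla G(X))$ of chart I. The inverse map is realized by entering hyperbolic space through a distant sphere, and leaving it through a horosphere where $\rho$ levels off at $2$.

In chart I, $v\cdot\mathsf s(0)$ is a function of $|X|$. So in chart III we can realize, for small times, the flows of radial functions of $X$ where $|X|\ne0,1$. Translations in $X$ are isometries. We therefore get the flows of $|X-X_1|^2$ and of linear functions of $X$, hence all translations. Lemma~\ref{elements}(ii) gives all quadratic forms in $P$, and these flows generate the affine symplectic group. By scaling, the flow of $G$ is now realizable at $X_0$, which proves the second statement.

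Where $P_1,P_2>0$ the flow of $P_1^2/P_2$ is realizable by Lemma~\ref{elements}(iii). So is that of $P_2X_1^2$, a sum of cubes of commuting linear forms. As in Lemma~\ref{supply}(i), these and linear maps generate the lift of $P_1\mapsto P_1/P_2$. This lift conjugates $P_2S(P_1/P_2)$ to $P_2S(P_1)$. Translations, and subtraction of a multiple of $S(P_1)$, move the base point anywhere.
\end{proof}

For small $\alpha>0$ put
\begin{equation}\label{scale}
\delta=\alpha^{7/4},\qquad X=X_0+\alpha x,\qquad P=\delta p.
\end{equation}
Let $\psi_\alpha$ denote $\psi$ in the variables $(X,P)$, and let $F_\alpha(X,P)=(X,P+\alpha\delta\nabla G(X))$. Let $t_\alpha$ be the twist about the origin by an angle $\alpha\tilde\theta_\alpha(\ell/\delta)$, where the odd functions $\tilde\theta_\alpha$ are bounded in $C_c^\infty$.

\begin{proposition}\label{tube}
Let $\psi\in\Gamma_0$, and fix an oriented axis with a unit normal $e_1$. There are points $o,o'$ on it, a chart I at $o$ and a chart II at $o'$, in both of which the axis is $(X_0,0)$ and $d\mathsf s(\partial_1)=e_1$, with the following property. For every small $\varpi>0$ there are metrics $\mathsf g_\alpha$, $0\le\alpha<\alpha_0$, such that:

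(a) they are Euclidean outside a cylinder of radius $\varpi$ about the axis, starting at distance $3$ after $o$ and ending at distance $1$ before $o'$;

(b) $\mathsf g_0$ is within $O(\varpi)$ of the Euclidean metric in $C^1$, and $\mathsf g_\alpha\to\mathsf g_0$ in $C^1$, apart from two lenses of diameter $O(\delta)$ and deflection $O(\alpha)$;

(c) on a fixed neighbourhood of the axis, $\mathsf g_\alpha$ induces $t_\alpha F_\alpha\psi_\alpha F_\alpha t_\alpha$ from chart I to chart II, and $\mathsf g_0$ induces the identity.
\end{proposition}
\begin{proof}
Under (\ref{scale}), the three types of generator (\ref{gens}) have amplitude and width $(\alpha\delta,\alpha)$, $(\alpha\delta,\delta)$ and $(\delta,\alpha)$. The values of $\mathsf A\lambda^{-3/2}$ are $\alpha^{5/4}$, $\alpha^{1/8}$ and $\alpha^{1/4}$. So Lemmas~\ref{elements} and \ref{charts} realize $F_\alpha\psi_\alpha F_\alpha$, on a fixed neighbourhood, by a $C^1$-convergent family of germs. Before and after it, pass through flat regions containing the images of the origins, and put lenses producing $t_\alpha$ there. Their estimates follow from Lemma~\ref{lens} by scaling.

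In Fermi coordinates the limiting germ is Euclidean up to a quadratic error in the distance from the axis, and exactly Euclidean near its ends. Use these coordinates to place all the germs along the given axis, and cut them off at radius $\varpi$.

It remains to orient chart II. A stratified element of Lemma~\ref{elements} can be chosen to induce exactly a Euclidean reflection. This differs from parallel transport by a reflection of the normal space, in a direction we may choose. Appending one such element, if needed, makes $d\mathsf s(\partial_1)=e_1$.
\end{proof}

\section{Lens Data Do Not Determine the Metric}
Fix $\psi$ from Proposition~\ref{cancel}. We define a metric $g_\alpha$ on $\R^n$ which is Euclidean outside two rooms, a channel and a tube.

\medskip\noindent\textit{The rooms.} Let $\chi$ increase from $0$ on $[0,\frac12]$ to $1$ on $[1,\infty)$, and put $R=(\delta/\alpha)\int\chi(t)t^{-2}dt$. About each of two points $o_1,o_2$ use the radial metric with
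\[w=w_0+(1-w_0)\chi(\rho/R),\qquad w_0=\big(1+\rho^2/(\alpha\delta)^2\big)^{-1/2}.\]
It is hyperbolic for $\rho<R/2$ and Euclidean for $\rho\geq R$, and $R\to0$. Every geodesic leaves the ball $\rho\le R$. By (\ref{sweep}),
\begin{equation}\label{lower}
2\ell/R\le\Theta(\ell)\le\pi\quad(\ell\le R),\qquad\Theta(0)=\pi,
\end{equation}
\begin{equation}\label{asympt}
\Theta(\ell)=2\arctan(\alpha\delta/\ell)+2\theta_\alpha(\ell)\quad(\ell<R/2).
\end{equation}
Here $\theta_\alpha$ is the twist caused by one crossing of the shell, and $\theta_\alpha(\delta t)/\alpha\to t$ in $C^\infty_{\rm loc}$.

Identify the hyperbolic core with a ball about $(0,1)$ in the upper half-space, and dilate about $X_0$ by $1/\alpha$. This gives the room coordinates of Section 4. The points $(a_\sigma,1)$ have $\rho=O(\delta)$, so they lie in the core. The room coordinates of a geodesic leaving room 1 are obtained from chart I by undoing the twist $\theta_\alpha$, applying $F_\alpha$, and rescaling by (\ref{scale}). For a geodesic entering room 2, chart II is obtained from the room coordinates by rescaling, applying $F_\alpha$, and undoing the twist. Accordingly we use Proposition~\ref{tube} with $t_\alpha$ the twist by $-\theta_\alpha(\ell)\chi_1(\ell/\delta)$. In the variables $(x,p)$, the tube then induces a map with bounded displacement which tends locally uniformly to $J\psi J$.

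\medskip\noindent\textit{The channel and the tube.} Let $L=|o'-o|$. Take a plane curve $\Upsilon:[0,L]\to\R^n$ of unit speed and small total curvature, whose curvature $\kappa$ is positive on $(1,2)$ and zero elsewhere. Its ends are $o_1$ and $o_2$. Put the tube on its final segment, with $o'=o_2$ and with $e_1$ the outward normal. Near the arc $\Upsilon([1,2])$ the Euclidean metric in Fermi coordinates is $(1+\kappa(t)y_1)^2dt^2+|dy|^2$. With $\mathsf v$ from (\ref{v}), replace it by
\[\Big(1+\kappa(t)\,\alpha t\,\mathsf v\big(y/(\alpha t)\big)\Big)^2dt^2+|dy|^2.\]
The change is confined to $|y|\le\alpha tQ_1$, and the Christoffel symbols stay bounded as $\alpha\to0$. For $|y|<\alpha t(Q+1)$ the metric is $dt^2+|dy|^2$. So this inner part of the channel transports lines by a rigid motion taking $o_1$ to $o$, which we use to place chart I at $o_1$. For small $\alpha$ the hypothesis of Proposition~\ref{cancel} now holds exactly.

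\medskip\noindent\textit{General position.} As $\alpha\to0$, geodesic segments of bounded length outside the two balls subconverge in $C^1$. A limit is a $\mathsf g_0$-geodesic off the arc. It may follow the arc for a while and leave along a tangent line, which does not meet the arc again. For small $\varpi$ these curves are nearly straight. Hence, for small $\alpha$, a geodesic which avoids the balls escapes in bounded time, and no geodesic visits the same ball twice in succession.

We claim that $\mathsf g_0$ can be adjusted so that the only limit curves from $o_1$ to $o_2$ are the chord and $\Upsilon$. A straight ray from $o_1$ which meets the tube makes a definite angle with its axis, so it misses $o_2$ if $\varpi$ is small. It remains to consider the tangent lines at $\Upsilon(t)$, $1\le t<2$. None passes through $o_2$. For $t$ near $2$ they do not pass through $o$, so by Proposition~\ref{tube}(c) they also miss $o_2$ after crossing the tube.

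The other values of $t$ form a compact interval. If one of these rays reaches $o_2$, it travels there from the tube off the axis. A finite-dimensional family of small conformal perturbations, supported just beyond the tube, near the axis but off it, can deflect such rays in all $m$ transverse directions. The vector in $\R^m$ by which the ray misses $o_2$ is then a submersion in $t$ and the parameters, near its zeros. Since $m>1$, Sard's theorem gives arbitrarily small parameters for which it has no zero. This proves the claim. We make the same perturbation in every $g_\alpha$. It does not affect geodesics near the axis.

\begin{proposition}\label{nontrap}
For small $\alpha$, no geodesic of $g_\alpha$ is trapped.
\end{proposition}
\begin{proof}
Otherwise, taking limit sets, there are bounded complete geodesics for a sequence $\alpha\to0$. Each visits the two balls alternately, infinitely often in both directions. By the claim, each passage between them is uniformly $C^1$-close either to the chord or to $\Upsilon$. Call it \textit{straight} or \textit{guided} accordingly.

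Suppose all passages are straight, and let $\ell_k\le R$ be the angular momentum at the $k$-th visit. The incoming and outgoing lines pass within $\ell_{k-1}$ and $\ell_{k+1}$ of the other centre. With (\ref{lower}) this gives
\[2\ell_k/R\le\Theta(\ell_k)\le C(\ell_{k-1}+2\ell_k+\ell_{k+1}).\]
For small $R$ it follows that $\sup\ell_k=0$, contradicting $\Theta(0)=\pi$. So there are guided passages.

Orient each guided passage from $o_1$ to $o_2$. Let $(x,p)$, $(\tilde x,\tilde p)$ and $(x',p')$ be the rescaled coordinates of its lines before the channel, after the channel and after the tube. Let $\Lambda$ be the supremum of $1+|p|+|\tilde p|+|p'|$ over the guided passages of the geodesic. Since the passages meet both balls, $\delta\Lambda=O(R)$.

In the channel use $t$ as parameter, and let $\mathsf p$ be the momentum dual to $y$. Put $Y=t\mathsf p-y$ and $\mu=\alpha+\sup(|y|+|\mathsf p|)$, so that $\mu\to0$. Hamilton's equations give
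\[\dot{\mathsf p}=\kappa\sqrt{1-|\mathsf p|^2}\,\nabla\mathsf v\in\C,\qquad\dot Y=t\dot{\mathsf p}+O(\mu^2),\qquad\frac{d}{dt}\frac yt=\frac Y{t^2}+O(\mu^2).\]
At $t=1$ we have $(\alpha x,\delta p)=(\mathsf p,Y)+O(\mu^2)$, and likewise for $(\tilde x,\tilde p)$ at $t=2$. The cone condition therefore gives $Y=O(\delta\Lambda+\mu^2)$ throughout. Also $|y|\le\alpha tQ_1$ for some $t$, since otherwise $\mathsf p$ would change by a definite amount. Hence $\mu=O(\alpha+\delta\Lambda)$, and $\mu^2=o(\delta\Lambda)$ by (\ref{scale}). We conclude that
\begin{equation}\label{channel}
|x|\le Q_1+o(\Lambda),\qquad\tilde x=x+o(\Lambda),\qquad\tilde p-p\in\C+o(\Lambda),
\end{equation}
while $(x',p')=(\tilde x,\tilde p)+O(1)$.

At a visit between two guided passages, (\ref{channel}) gives $\Theta\le\alpha(O(1)+o(\Lambda))$. By (\ref{lower}) the momentum there is $O(1)+o(\Lambda)$. At a visit between a guided and a straight passage, the plane of motion contains both lines, and $\Theta\le\pi$. At both ends the chord lies on the side $-e_1$ of $\Upsilon$. Therefore $p=te_1+o(\Lambda)$ at such a visit to room 1, and $p'=-t'e_1+o(\Lambda)$ at such a visit to room 2, with $t,t'\ge0$. But $p'-p\in\C+O(1)+o(\Lambda)$. So in every case $|p|+|p'|=O(1)+o(\Lambda)$, and $\Lambda$ is bounded.

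Take a maximal string of guided passages and pass to a diagonal limit. By (\ref{channel}) each passage tends to a link. Note that $\nu=0$ when $|x|<Q$, because the geodesic then stays in the flat part of the channel. By (\ref{asympt}), the momenta at visits inside the string are bounded away from zero, and these visits tend to joins. At a finite end of the string $\Theta$ is bounded below, so (\ref{asympt}) forces the momentum to tend to zero. The limit is a complete chain, contrary to Proposition~\ref{cancel}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
First let $N=1$. Fix a small $\alpha$, put $g^{(0)}=g_\alpha$, and let $M$ be a Euclidean ball containing the whole construction in its interior. Its boundary is strictly convex, and it is nontrapping by Proposition~\ref{nontrap}.

Let $g^{(1)}$ be obtained by inserting the lenses of Proposition~\ref{cancel}. That proposition shows that every $g^{(1)}$-geodesic entering $M$ leaves it, and that the two scattering relations agree. By strict convexity the exit time is continuous on the compact set $\partial_+(SM)$, so these orbits fill an open and closed subset of $SM$. Hence $g^{(1)}$ is nontrapping. By the first variation formula, the two length functions have the same differential on the connected interior of $\partial_+(SM)$. They agree on short boundary chords, so they are equal.

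Each lens is rotationally symmetric and hyperbolic near the boundary of its ball. Matching the conformal radial coordinate $\int w\,d\rho/\rho$ from the boundary inwards gives a smooth radial diffeomorphism, equal to the identity near the boundary, which makes the lens conformal to the hyperbolic metric. After this change $g^{(1)}$ is conformal to $g^{(0)}$.

An isometry between the two metrics which fixes $\partial M$ is the identity near $\partial M$. By continuation it is the identity on the connected complement of the lens balls, where the metrics coincide. It therefore preserves each lens ball. This is impossible: $g^{(0)}$ has constant curvature there, while $g^{(1)}$ does not, since its twist is nontrivial.

For general $N$, use in Sections 4 and 5 the union of $N$ widely separated translates of the set $\{a_\sigma\}$. Replace $T$, $\hat W$, $W^\sharp$ and $E_i$ by the products of their translates, and choose $u$, $L_0$, $Q$ and $H^{\rm far}$ for the union. The proofs are unchanged. Let $g^{(j)}$ contain the lenses of the $j$-th translate only. Each $g^{(j)}$ has the lens data of $g^{(0)}$, and the preceding paragraph distinguishes any two of them.
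\end{proof}

\end{document}
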